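# Completeness of the analytic Bethe ansatz for gl(m|n) spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the joint eigenvalues of the transfer matrices of the trigonometric $\mathfrak{gl}(m|n)$ chain are exactly Tsuboi's pole-free dressed vacuum forms. In a given weight space, each has exactly one eigenvector up to scale. The quantum space may come from any real simple module of the affine Hecke algebra. This includes the homogeneous periodic chain in an arbitrary skew Young diagram representation, at every $q$ that is not a root of unity. We also treat rational chains, and obtain perfect integrability of every irreducible tensor product of evaluation $Y(\mathfrak{gl}_N)$-modules.

## 1. Introduction

Tsuboi [T] proposed formulas, the *dressed vacuum forms*, for the eigenvalues of the fused transfer matrices of the $\mathfrak{sl}(m|n)$ vertex model. He proved that the Bethe equations make them pole-free, and he expected the same picture for quantum spaces labelled by skew Young diagrams. The principle behind the method is that the eigenvalues are *exactly* the pole-free dressed vacuum forms. We prove this principle.

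### 1.1. Previous results

Following Lu [L], call a space *perfectly integrable* if the algebra of transfer matrices (the *Bethe algebra*) is Frobenius and acts cyclically on it. Lu conjectures this property for rational chains.

* **Vector representations.** Completeness and perfect integrability for rational chains are due to Mukhin–Tarasov–Varchenko [MTV] for $\mathfrak{gl}_N$ and to Chernyak–Leurent–Volin [CLV] for $\mathfrak{gl}(m|n)$. See [RTV] for twisted trigonometric $\mathfrak{gl}_N$ chains.
* **Higher representations.** There are results in rank one [TV, MG, LM], and for generic inhomogeneities [MN, RV, IMR].
* **Form of the eigenvalues.** For generic twist, eigenvalues are expressed through Baxter polynomials in [FH, Zh].

I know of no earlier completeness theorem for homogeneous higher-rank chains in general representations, or for the homogeneous periodic chain of [T]. Even for the XXZ chain, the recent paper [JLMT] describes completeness of the $Q$-system as supported by numerical tests.

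### 1.2. The model

Fix $q\in\mathbb C^*$, not a root of unity, and put $p=q^2$, $\delta=q-q^{-1}$. The affine Hecke algebra $H_L$ has generators $T_1,\dots,T_{L-1}$ and $X_1^{\pm1},\dots,X_L^{\pm1}$, normalized by
$$(T_i-q)(T_i+q^{-1})=0,\qquad T_iX_iT_i=X_{i+1}.$$
The $T_i$ generate the finite Hecke algebra $H^0_L$.

A *module* is a finite-dimensional right module over some $H_L$, and $L$ is its *rank*. We write $S\circ M$ for the induction product. The *letters* of a simple module are the roots of the polynomial by which $\prod_i(x-X_i)$ acts. A module $M$ is **real** if $M$ and $M\circ M$ are simple.

The one-dimensional modules are the *rows* ($T_i=q$, $X_{i+1}=pX_i$) and the *columns* ($T_i=-q^{-1}$, $X_{i+1}=X_i/p$). Let $C^a(x)$ be the column with letters $p^{a-1}x,\dots,px,x$, and put $[x]=C^1(x)$. The Grothendieck ring of modules is the polynomial ring on the columns [Z].

Let $V=\mathbb C^{m|n}$ have basis $e_1,\dots,e_k$, with parities $\epsilon_a=\pm1$ in any order. Let $\mathsf P$ be the graded flip. The algebra $H_L^0$ acts on $V^{\otimes L}$ through
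$$e_a\otimes e_a\mapsto\epsilon_aq^{\epsilon_a}e_a\otimes e_a,\qquad e_a\otimes e_b\mapsto\mathsf P(e_a\otimes e_b)+\delta\,\mathbf 1_{a<b}\,e_a\otimes e_b\quad(a\ne b).$$
Fusion is the Schur–Weyl functor $F(M)=M\otimes_{H_L^0}V^{\otimes L}$. It is exact, takes values in $U_q(\widehat{\mathfrak{gl}}(m|n))$-modules, and sends $\circ$ to $\otimes$.

The intertwiners
$$\varphi_i=T_i+\frac{\delta X_{i+1}}{X_i-X_{i+1}}$$
satisfy the braid relations and permute the $X_j$. Their product along the permutation exchanging two blocks defines the $R$-matrix $R_{S,M}:S\circ M\to M\circ S$. It is defined after a generic rescaling of the letters of $S$.

Fix a simple module $M$ of rank $L$ and a twist $g=\operatorname{diag}(g_1,\dots,g_k)\in GL(V)$. The transfer matrices on the quantum space $W=F(M)$ are
$$\mathsf T_S=\operatorname{str}_{F(S)}\big((g\otimes1)\,\mathsf P\,F(R_{S,M})\big).$$
As usual, $\mathsf T_S$ is additive in exact sequences and multiplicative under $\circ$, so these operators commute. They preserve each weight space $W_\lambda$, where $\lambda_a\ge0$ and $\sum\lambda_a=L$.

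Let $\tau f(x)=f(px)\tau$, and set
$$D=\sum_{a\ge0}(-1)^a\,\mathsf T_{C^a(x)}\,\tau^a .$$
The coefficients of $D$ generate the Bethe algebra. By the standard identity between rows and columns, the coefficient of $\tau^a$ in $D^{-1}$ is the transfer matrix of the row $x,px,\dots,p^{a-1}x$.

We assume
$$g_a/g_b\in q^{\mathbb Z}\ \Longrightarrow\ g_a=g_b. \tag{T}$$
This allows the periodic chain $g=1$.

### 1.3. Results

**Theorem A.** *Let $M$ be real and assume* (T). *The Bethe algebra of $W_\lambda$ is a finite-dimensional local complete intersection, and $W_\lambda$ is its regular representation. In particular, $W_\lambda$ is perfectly integrable and every joint eigenspace in it is one-dimensional.*

Let $Q_0(x)$ be the polynomial $\prod_i(x-X_i)$ on $M$, and let $Q_k=1$. Consider tuples $Q=(Q_1,\dots,Q_{k-1})$ of monic polynomials with
$$\deg Q_a=\lambda_{a+1}+\dots+\lambda_k,\qquad Q_a(0)\neq0.$$
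The **dressed vacuum form** of $Q$ is
$$D_Q=(1-z_1\tau)^{\epsilon_1}\cdots(1-z_k\tau)^{\epsilon_k},\qquad z_a=g_aq^{\epsilon_a\lambda_a}\frac{Q_{a-1}(p^{-\epsilon_a}x)\,Q_a(p^{\epsilon_a}x)}{Q_{a-1}(x)\,Q_a(x)}.$$
Up to normalization, this is the generating series of [T] in a multiplicative spectral parameter.

Let $S_t$ be $S$ with its letters multiplied by $1+t$. Let $\nu(S)$ be the order of the pole of $R_{S_t,M}$ at $t=0$.

Now take any series $D'=1+\sum_{a\ge1} D'_a(x)\tau^a$ with rational coefficients regular at $0$ and $\infty$. Define $\mathsf T^{D'}_S(t)$ by writing the class of $S$ as a polynomial in columns and substituting $(-1)^aD'_a((1+t)x)$ for $C^a(x)$. For skew diagrams this is the Jacobi–Trudi determinant of [T]. We call $D'$ **pole-free** if
$$\operatorname{ord}_{t=0}\mathsf T_S^{D'}(t)\ge-\nu(S)\ \text{ for every simple }S,\ \text{ with equality for }S=M. \tag{P}$$
Thus only the poles already present in the Boltzmann weights are allowed.

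**Theorem B.** *Let $M$ be real and assume* (T). *Assume that the $g_a$ are distinct or that $\lambda_1\ge\dots\ge\lambda_k$. Then $Q\mapsto D_Q$ is a bijection from the tuples with $D_Q$ pole-free onto the joint eigenvalues of $D$ on $W_\lambda$.*

The ordering assumption loses nothing, since permuting the triples $(\epsilon_a,g_a,\lambda_a)$ does not change the spectrum (Lemma 5). Repeated and singular Bethe roots are allowed.

For the chain actually studied in [T], the conditions become elementary.

**Corollary C.** *Let $M=[w_1]\circ\dots\circ[w_L]$ with $w_i/w_j\notin p^{\mathbb Z\setminus0}$. In Theorem B, $D_Q$ is pole-free if and only if $Q_0(x)D_Q$ and $D_Q^{-1}Q_0(x/p)$ have polynomial coefficients.*

*If moreover $q>0$ and $|w_i|=|g_a|=1$, the transfer matrices are diagonalizable and there are exactly $L!/\prod_a\lambda_a!$ such tuples. This includes the homogeneous periodic Perk–Schultz model.*

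The rational chain is defined in the same way from the degenerate affine Hecke algebra (see §6).

**Theorem D.** *In the rational case, let $M$ be real and let $g$ be any invertible diagonal twist.*

1. *The conclusion of Theorem A holds on each multiplicity space of the centralizer of $g$ in $\mathfrak{gl}(m|n)$.*
2. *Take a joint eigenvalue on such a space for the vector chain whose inhomogeneities are the letters of $M$. It occurs in the corresponding space for $F(M)$ if and only if it is pole-free.*
3. *Statement 1 holds for every finite-dimensional irreducible tensor product of evaluation $Y(\mathfrak{gl}_N)$-modules.*

**Scope.** Modules attached to skew Young diagrams are real [NT, KKKO]. Every simple product of real modules is real, and so is every power of a real module (§2). So the theorems cover homogeneous chains of any length in any skew representation. We make no claim about roots of unity, non-real modules, or super chains mixing covariant and contravariant sites.

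**Method.** We realize $W_\lambda$ as a tensor product of two sheaves on a Calogero–Moser space, one depending on $M$ and one on $(g,\lambda)$. This is an algebraic form of the quantum–classical duality of [GZZ, TZZ, BLZZ]. The main new step, Theorem 8, shows that a real module gives a line bundle on a smooth subvariety. It uses $R$-matrix arguments of Kang–Kashiwara–Kim–Oh [KKKO] and is inspired by the description of Mirković–Vilonen cycles by pole orders [Ka]. Formula (4) is modelled on Wilson's Baker function [W], and §5 is a matrix form of the Bäcklund flow of [KSZ].

## 2. R-matrices and real modules

The $R$-matrix is natural in both arguments, and the $R$-matrix of a product is the composite of those of its factors. So pole orders are subadditive under products and do not increase on subquotients, in either argument. Every simple module is a subquotient of the product of its letters.

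**Lemma 1.** *If $S$ is a row or column with last letter $x$, then $Q_0(x)R_{S,M}$ is regular. If $M$ is a row or column, then $R_{S,M}$ is regular unless the first letter of $M$ is a letter of $S$.*

*Proof.* It suffices to take the other module of rank one. Let $S$ have letters $x_1,\dots,x_a$ and $T_i=\theta$, and let $M=[X]$. Since
$$\theta+\frac{\delta x_j}{X-x_j}=\theta\,\frac{X-x_{j-1}}{X-x_j},$$
the generator $u$ of $M\circ S$ satisfies
$$u\varphi_1\cdots\varphi_a=u\Big(T_1\cdots T_a+\sum_{j=1}^a\frac{\delta\theta^{a-j}x_j}{X-x_a}\,T_1\cdots T_{j-1}\Big).$$
For the second assertion, take $S=[x]$. The product $\varphi_L\cdots\varphi_1$ telescopes in the same way, using $\theta+\delta x/(X_j-x)=\theta^{-1}(X_{j+1}-x)/(X_j-x)$. ∎

For the rest of this section, $M$ is real. Let $\nu'(S)\in\mathbb Z$ be the pole order of $R_{S_t,M}^{-1}$, and put $d(S)=\nu(S)+\nu'(S)\ge0$. The leading coefficient of $R_{M_t,M}$ is a nonzero endomorphism of the simple module $M\circ M$. It is therefore a scalar, and $d(M)=0$.

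**Lemma 2** (after [KKKO]). *Let $S$ be simple. If $d(S)=0$, then $M\circ S$ is simple. If $d(S)>0$, then $M\circ S$ is reducible and each composition factor $S'$ has $d(S')<d(S)$.*

*Proof.* We use the following fact and its mirror image. If submodules $I\subset M_1\circ M_2$ and $J\subset M_2\circ M_3$ satisfy $I\circ M_3\subset M_1\circ J$, then some submodule $K\subset M_2$ satisfies $I\subset M_1\circ K$ and $K\circ M_3\subset J$.

To prove the fact, apply the Schur–Weyl equivalence with $U_q(\widehat{\mathfrak{sl}}_N)$ for large $N$ [CP]. Then take $F(K)$ to be the image of the contraction $F(M_1)^*\otimes F(I)\to F(M_2)$.

Let $r$ and $r'$ be the leading coefficients of $R_{S_t,M}$ and its inverse, and put $P=M\circ S$. At $t=0$, the map $t^{\nu(M)+\nu(S)}R_{P_t,M}$ is a nonzero multiple of $1\circ r$. For a nonzero submodule $I\subset P$, naturality gives $I\circ M\subset M\circ r^{-1}(I)$. The fact forces $K=S$, so $\operatorname{im}r\subset I$. Hence
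$$\nu(P/I)<\nu(M)+\nu(S).$$
For a proper submodule $I$ we likewise have $M\circ r'(I)\subset I\circ M$. The mirror fact gives $r'(I)=0$, so
$$\nu'(I)<\nu'(M)+\nu'(S).$$

If $d(S)=0$, then $r$ is bijective, so $P$ is simple. If $d(S)>0$, then $rr'=0$, so $I=\operatorname{im}r$ is nonzero and proper. Both $I$ and $P/I$ then have $d<d(S)$. ∎

By subadditivity of $d$ and induction, a product of real modules whose pairwise products are simple is itself simple. Applying this to its square shows that it is real.

**Lemma 3.** *Let $\operatorname{Res}S$ be the restriction of $S$ that forgets the first letter. Then $\nu(\operatorname{Res}S)\le\nu(S)$, and $\nu(\operatorname{Res}M)<\nu(M)$.*

*Proof.* The Mackey filtration of $\operatorname{Res}(M\circ S)$ has submodule $(\operatorname{Res}M)\circ S$, generated by $M\otimes S$. Its quotient is $M\circ\operatorname{Res}S$, generated by $(M\otimes S)T_L\cdots T_1$.

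The intertwiner defining $R_{S_t,M}$ equals $\varphi_L\cdots\varphi_1$ times the intertwiner for $\operatorname{Res}S$. Proper subwords of $T_L\cdots T_1$ send $M\otimes S$ into the submodule. So on generators, $R_{S_t,M}$ followed by the quotient map is $R_{(\operatorname{Res}S)_t,M}$. This gives the first inequality.

For $S=M$, the leading coefficient is a scalar. It sends the generators into the submodule, so the inequality is strict. ∎

## 3. The chain as an intersection

### 3.1. The double affine Hecke algebra

Let $\mathbb H$ be generated by $H_L$ and $\pi^{\pm1}$, with the relations
$$\pi X_i=X_{i+1}\pi\ \ (i\bmod L),\qquad \pi T_i=T_{i+1}\pi\ \ (i\le L-2),\qquad \pi^L\text{ central}.$$
Put
$$Y_i=T_{i-1}\cdots T_1\,\pi\,T_{L-1}^{-1}\cdots T_i^{-1}.$$
The $T_i$ and $Y_i^{\pm1}$ generate a second affine Hecke algebra $H^Y$, which contains $\pi$. Let $e$ be the symmetrizer of $H^0_L$, and $e'$ that of $T_2,\dots,T_{L-1}$.

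Let $\mathcal C_L$ be the variety of quadruples $(X,Y,v,w)$, modulo change of basis, with $X,Y\in GL_L$, $v$ a column, $w$ a row, and
$$pXY-YX=vw. \tag{1}$$

We use the following results of Cherednik [Ch] and Oblomkov [O]. Their $Y_1$ is the inverse of ours.

* Multiplication gives $\mathbb H=\mathbb C[X^{\pm1}]\otimes H_L^0\otimes\mathbb C[Y^{\pm1}]$. There is an anti-involution $*$ fixing the $T_i$ and exchanging $X_i$ with $Y_i$.
* The variety $\mathcal C_L$ is smooth and irreducible of dimension $2L$. At each point, $X$ and $Y$ have no common nonzero proper invariant subspace.
* The algebra $\mathbb H$ is Azumaya over its centre $Z\cong e\mathbb He$, and $\mathbb H=\mathbb He\otimes_Ze\mathbb H$.
* There is an isomorphism $\operatorname{Spec}Z\cong\mathcal C_L$. It sends a simple left module $\mathcal V$ to the operators $X=X_1$ and $Y=q^{-1}Y_1$ on $e'\mathcal V$. Symmetric functions of the $X_i$ and of the $Y_i$ are central, and correspond to those of the eigenvalues of $X$ and of $qY$.

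In particular, $*$ acts on $\mathcal C_L$ by
$$(X,Y,v,w)\mapsto(qY^t,\ q^{-1}X^t,\ w^t,\ v^t). \tag{2}$$
As a direct summand of $\mathbb H$, the ring $Z$ is flat over $\mathbb C[Y^{\pm1}]^{S_L}$. So the locus in $\mathcal C_L$ with a given spectrum of $Y$ has dimension $L$.

For a module $M$ of rank $L$ and a finite-dimensional left $H^Y$-module $N$, define the $Z$-modules
$$\mathcal M=M\otimes_{H_L}\mathbb He,\qquad \mathcal N=e\mathbb H\otimes_{H^Y}N.$$
Let $\Lambda_M,\Lambda_N\subset\mathcal C_L$ be their scheme-theoretic supports.

The module $\mathcal M$ is a direct summand of $M\otimes\mathbb C[Y^{\pm1}]$, so it is finite projective over $\mathbb C[Y^{\pm1}]^{S_L}$. It is therefore Cohen–Macaulay of pure dimension $L$, and $\Lambda_M$ is finite over the space of spectra of $Y$. The same holds for $\mathcal N$ with $X$ in place of $Y$. Finally,
$$M\otimes_{H_L^0}N=M\otimes_{H_L}\mathbb H\otimes_{H^Y}N=\mathcal M\otimes_Z\mathcal N. \tag{3}$$

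**Lemma 4.** *The ring $Z$ is generated by the symmetric Laurent polynomials in the $X_i$, those in the $Y_i$, and the functions $wX^aY^bv$ with $a,b\ge0$. At every point, the vectors $X^aY^bv$ span $\mathbb C^L$ and the rows $wY^bX^a$ span its dual.*

*Proof.* By classical invariant theory, $Z$ is generated by the inverse determinants, the traces of words in $X,Y$, and the functions $w(\text{word})v$. Relation (1) reorders a word at the cost of terms containing $vw$.

By induction on length, every $w(\text{word})v$ is a polynomial in the ordered ones. Modulo such polynomials, every trace is a multiple of some $\operatorname{tr}X^aY^b$. If $a,b>0$, moving one $X$ around the trace expresses $(p^b-1)\operatorname{tr}X^aY^b$ as such a polynomial.

The spanning statements follow from the same reordering and the irreducibility of the pair $X,Y$. ∎

### 3.2. The twist module

Let $\pi$ act on $V^{\otimes L}$ by moving the last factor to the front, with the Koszul sign, and applying $g$ to it. This makes $N=(V^{\otimes L})_\lambda$ a left $H^Y$-module. By (3), $W_\lambda=\mathcal M\otimes_Z\mathcal N$. Let $N^*$ be the same space, regarded as a right $H_L$-module through $*$. Put
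$$\Delta_a=\{g_aq^{1-\lambda_a},\,g_aq^{3-\lambda_a},\dots,g_aq^{\lambda_a-1}\}.$$
The words *lowest* and *highest* for such a string refer to the power of $p$.

**Lemma 5.** *The module $N^*$ is the product over $a$ of the rows ($\epsilon_a=1$) and columns ($\epsilon_a=-1$) with letters $\Delta_a$. Under* (T), *it is real and independent of the order of its factors.*

*Proof.* Over $H^0_L$, the space $N$ is induced from the line spanned by $n_0=e_1^{\otimes\lambda_1}\otimes\dots\otimes e_k^{\otimes\lambda_k}$. Let $i$ be the first position carrying $e_a$. In $Y_in_0$, every crossing of two different basis vectors is a pure graded flip. Hence $Y_in_0=g_aq^{-\epsilon_a(\lambda_a-1)}n_0$. The other eigenvalues follow from $Y_{i+1}=T_iY_iT_i$.

Rows and columns are real. Their product with $[\xi]$ is simple unless $\xi$ is one of the two outer neighbours of their string [Z]. Under (T), if $\lambda_a\ge\lambda_b$, then $\Delta_b$ avoids the neighbours of $\Delta_a$. By Lemma 2 and subadditivity of $d$, all pairwise products are simple. So $N^*$ is real. Being simple, it is determined by its class in the commutative Grothendieck ring. ∎

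### 3.3. Transfer matrices are central

Put $s=\tau^{-1}$, and define a series with coefficients in $Z(x)$:
$$E=1+w(x-X)^{-1}(s-Y)^{-1}v=1+\sum_{a\ge1}w(x-X)^{-1}Y^{a-1}v\,\tau^a. \tag{4}$$
We write $E_\zeta$ for its value at $\zeta\in\mathcal C_L$. Relation (1) gives $(s-Y)(x-X)+vw=p^{-1}(x-pX)(s-pY)$. Hence
$$E^{-1}=1-p\,w(s-pY)^{-1}(x-pX)^{-1}v. \tag{5}$$
Write $E(x,s)$ for (4) with $x$ and $s$ treated as commuting variables. The rank-one determinant formula gives
$$E(x,s)=\frac{\det\big(x(s-Y)-X(s-pY)\big)}{\det(x-X)\det(s-Y)},\qquad E(0,s)=\frac{\det(s-pY)}{\det(s-Y)}. \tag{6}$$
Since $p^b\neq1$ for $b>0$, each $\operatorname{tr}Y^b$ is a polynomial in the coefficients of $E(0,s)$.

**Proposition 6.** *Put $y_a=g_aq^{-\epsilon_a\lambda_a}$. For every module $M$ of rank $L$, on $F(M)_\lambda$ we have*
$$D=E\cdot\prod_a(1-y_a\tau)^{\epsilon_a}.$$

*Proof.* It suffices to treat the universal chain $\mathbb H\otimes_{H^Y}N=\mathbb C[X^{\pm1}]\otimes N$, over the field $\mathbb C(X_1,\dots,X_L)$.

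At $x=\infty$, the $R$-matrix is the triangular braiding of the finite quantum group. Its diagonal part on weights $(\lambda',\lambda)$ is $\prod_a q^{-\epsilon_a\lambda'_a\lambda_a}$. So the coefficients of $D(\infty)$ are signed supercharacters of exterior powers, and $D(\infty)=\prod_a(1-y_a\tau)^{\epsilon_a}$.

By Lemma 1, (4) and (5), both $D\,D(\infty)^{-1}$ and $E$ have the following properties for $a\geq 1$:

* the $a$-th coefficient $E_a$ vanishes at $\infty$ and has poles only at the $X_j$;
* the $a$-th coefficient $\bar E_a$ of the inverse series has poles only at the $p^{1-a}X_j$.

For $a\ge2$ the two sets of poles are disjoint. So the identity
$$E_a+\bar E_a=-\sum_{0<b<a}E_b(x)\,\bar E_{a-b}(p^bx) \tag{7}$$
determines the whole series from $E_1$. It remains to compare the first coefficients.

The Lax operator at site $j$ has residue $-\delta X_j\mathsf P_{0j}$ at $x=X_j$. Using $\operatorname{str}_0\mathsf P_{0j}=1$, we get the usual residue formula
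$$\mathsf T_{[\infty]}-\mathsf T_{[x]}=\delta\sum_j\frac{X_jh_j}{x-X_j},\qquad h_j=\varphi_{j-1}\cdots\varphi_1\,\pi\,\varphi_{L-1}\cdots\varphi_j. \tag{8}$$
The normalized intertwiners and $\pi$ generate $S_L\ltimes\mathbb Z^L$, and $h_j$ is the $j$-th translation times $\prod_{l\ne j}(qX_l-q^{-1}X_j)/(X_l-X_j)$. So the right side of (8) is central in the localization of $\mathbb H$.

Take a generic simple $\mathbb H$-module. By centrality, $h_1$ acts by a scalar $\eta_i$ on each eigenspace $X_1=\xi_i$. Expand $Y_1=\pi T_{L-1}^{-1}\cdots T_1^{-1}$ in intertwiners. The only term preserving the eigenspaces of $X_1$ is $h_1$. So in the eigenbasis of $X$ we have $Y_{ii}=q^{-1}\eta_i$. By (1),
$$w(x-X)^{-1}v=(p-1)\operatorname{tr}\big(X(x-X)^{-1}Y\big)=\delta\sum_i\frac{\xi_i\eta_i}{x-\xi_i}.$$
This agrees with (8). ∎

**Lemma 7.** *Let $M$ be simple, and consider $\widehat D=E\det(1-Y\tau)$ over the ring $\mathcal O(\Lambda_M)$. For every $S$, the function $t^{\nu(S)}\mathsf T_S^{\widehat D}(t)$ is regular at $t=0$. If $M$ is real and $S=M$, its value there is a unit.*

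*Proof.* Take $V=\mathbb C^{L|0}$ and $\lambda=(1,\dots,1)$. As $g$ varies, the spaces $F(M)_\lambda$ are all the fibres of the free $\mathbb C[Y^{\pm1}]$-module $M\otimes_{H_L}\mathbb H$. An element of $Z$ that vanishes on all these fibres annihilates $\mathcal M$.

On each fibre, $\widehat D$ acts as $D$, by Proposition 6. This gives the pole bounds. For real $M$, the leading coefficient of $\mathsf T_{M_t}$ is a fixed nonzero multiple of $\operatorname{str}_0(g_0\mathsf P)=g$. This operator acts on $F(M)_\lambda$ as $\prod_iY_i$. ∎

## 4. Real modules give smooth subvarieties

**Theorem 8.** *Let $M$ be real of rank $L$.*

(a) *The scheme $\Lambda_M$ is smooth and irreducible of dimension $L$, and $\mathcal M$ is a line bundle on it.*

(b) *Let $E'$ be a pole-free series with $E'(\infty)=1$ and $E'(0,s)=\prod_{i=1}^L\frac{s-p\eta_i}{s-\eta_i}$, where all $\eta_i\ne0$. Then $E'=E_\zeta$ for some $\zeta\in\Lambda_M$.*

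### Step 1. A unipotent group

Let $\Sigma$ be a finite union of strings $\{\xi_1,\dots,\xi_{r-1}\}$, with $\xi_{i+1}=p\xi_i$, lying in distinct cosets of $p^{\mathbb Z}$. Choose it to contain the letters of $M$.

Let $A$ be the complexified Grothendieck ring of modules with letters in $\Sigma$. Then $A=\mathbb C[G]$, where $G$ is a product of upper unitriangular groups, one of size $r$ for each string. The matrix entries are
$$u_{ij}=(-1)^{j-i}[C^{j-i}(\xi_i)].$$
The entry $(u^{-1})_{ij}$ is the class of the row $\xi_i,\dots,\xi_{j-1}$.

Put $O=\mathbb C[[t]]$ and $K=\mathbb C((t))$. A series $D'$ gives a point $\gamma_{D'}\in G(K)$ with entries $D'_{j-i}((1+t)\xi_i)$. The map $D'\mapsto\gamma_{D'}$ is multiplicative, and $\mathsf T_S^{D'}=[S](\gamma_{D'})$.

For $f\in A$, let $\nu(f)$ be the maximum of $\nu(S)$ over the simple classes occurring in $f$. This defines an algebra filtration of $A$. Put $\mu=[M]$. On $A$, condition (P) reads
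$$t^{\nu(f)}f(\gamma)\in O\quad(f\in A),\qquad t^{\nu(\mu)}\mu(\gamma)\in O^\times. \tag{9}$$
We also use (9) with $O$ replaced by $R[[t]]$, for any commutative $\mathbb C$-algebra $R$.

Taking the summand of $\operatorname{Res}$ with first letter $\xi_l$ defines a derivation of $A$. It sends $u_{i,l+1}$ to $-u_{il}$ and kills the other entries. These derivations generate the right translation action of $G$. By Lemma 3, right translations preserve the filtration and fix $\mu$ modulo lower terms.

Therefore **(9) is invariant under right multiplication by $G(O)$**, over any $R$. Since $\Sigma$ is arbitrary, (P) is invariant under right multiplication by series with constant coefficients.

### Step 2. A grading

Let $A_0\subset A$ be the span of the simple classes with $d=0$. Suppose $d(S)=d(S')=0$, and let $S''$ be a composition factor of $S\circ S'$. Then
$$\nu(S'')\le\nu(S)+\nu(S'),\qquad \nu'(S'')\le-\nu(S)-\nu(S').$$
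Since $d(S'')\ge0$, both are equalities. So $A_0$ is a subalgebra, graded by $\nu$, and $\mu$ is a homogeneous element of it.

By Lemma 2, for each $f\in A$ we have $\mu^jf\in A_0$ for large $j$. Hence
$$B=A[\mu^{-1}]=A_0[\mu^{-1}]$$
is $\mathbb Z$-graded. Equivalently, $\mathbb C^*$ acts on the smooth irreducible variety $U=\{\mu\neq0\}\subset G$, with $c^*b=c^jb$ for $b\in B_j$.

Let $\deg$ denote the top degree in $B$. For $f\in A$ and large $j$,
$$j\nu(\mu)+\deg f=\nu(\mu^jf)\le j\nu(\mu)+\nu(f),$$
so $\deg f\le\nu(f)$.

Condition (9) implies $t^jb(\gamma)\in O$ for all $b\in B_j$, since $B=A_0[\mu^{-1}]$. The converse follows from $\deg\le\nu$, and from applying the bound to $\mu^{\pm1}$. Thus
$$\gamma\text{ satisfies (9)}\iff\gamma=t^{-1}\cdot\gamma_0\ \text{ for some }\gamma_0\in U(O), \tag{10}$$
where the dot denotes the $\mathbb C^*$-action.

### Step 3. The tangent space bound

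Let $G_-$ be the group of unitriangular matrices with off-diagonal entries in $t^{-1}\mathbb C[t^{-1}]$. Every element of $G(K)$ factors uniquely in $G_-\cdot G(O)$. Let $\mathcal Z\subset G_-$ be the locally closed subscheme defined by (9). It has finite type, because the entries have bounded poles.

By (10), the points of $\mathcal Z$ form the image of $U(O)$. The class of $t^{-1}\cdot\gamma_0$ modulo $G(O)$ depends algebraically on a finite jet of $\gamma_0$. Jet schemes of a smooth irreducible variety are irreducible, so **$\mathcal Z$ is irreducible**.

We claim that **every tangent space of $\mathcal Z$ has dimension at most $L$**.

Fix $\gamma=t^{-1}\cdot\gamma_0\in\mathcal Z$. Inside the $K$-vector space $T_\gamma G$, consider two $O$-lattices:

* $\Theta$, the image under $t^{-1}$ of the tangent lattice of $U$ along $\gamma_0$;
* $\Theta_0=\gamma\cdot\operatorname{Lie}G(O)$.

By (10) over the dual numbers, $\Theta$ consists of the first-order deformations satisfying (9). Step 1 gives $\Theta_0\subset\Theta$. The tangent space of $G_-$ meets $\Theta_0$ trivially. So $T_\gamma\mathcal Z$ embeds in $\Theta/\Theta_0$.

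Let $\omega=\bigwedge du_{ij}$ be the invariant volume form of $G$. The ratio $c^*\omega/\omega$ is a unit on $\mathbb C^*\times U$ that equals $1$ at $c=1$. So it equals $c^\kappa$ for an integer $\kappa$. The form $\omega$ has order $-\kappa$ on a basis of $\Theta$, and order $0$ on a basis of $\Theta_0$. Hence
$$\dim\Theta/\Theta_0=\kappa .$$

To bound $\kappa$, work first in one factor of $G$. For $i<j\le r$, let $m_{ij}$ be the minor with rows $1,\dots,i$ and columns $j-i+1,\dots,j$. Put $m_{0j}=1$. The Jacobian of the $m_{ij}$ with respect to the $u_{ij}$ is triangular, with diagonal entries $m_{i-1,j-1}$. Taking the product over the factors of $G$, we obtain
$$\bigwedge d\log m_{ij}=\pm\,\omega/\Phi,\qquad \Phi=\prod_{\text{strings}}\ \prod_{i<r}m_{ir}.$$
At a general point of $U$, each $c^*d\log m_{ij}$ has a finite limit as $c\to\infty$. So $c^\kappa/c^*\Phi$ stays bounded, and
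$$\kappa\le\deg\Phi\le\nu(\Phi).$$

Let $\nu_l$ be the filtration defined by the quantum module $[\xi_l]$ in place of $M$. By Lemma 1, we have $\nu_l(u_{ij})\le\mathbf 1_{i=l}$ and $\nu_l((u^{-1})_{ij})\le\mathbf 1_{j=l+1}$. Also, $\nu_l$ vanishes on the other factors of $G$.

The minor $m_{ir}$ uses rows $1,\dots,i$ of $u$. Up to sign, it is also a minor of $u^{-1}$ using columns $i+1,\dots,r$. Hence $\nu_l(m_{ir})\le\mathbf 1_{i=l}$, and so $\nu_l(\Phi)\le1$. Summing over the $L$ letters of $M$ gives $\nu(\Phi)\le L$. This proves the claim.

### Step 4. Smoothness

By Lemma 7 and Step 1, $\gamma_E$ satisfies (9) over $\mathcal O(\Lambda_M)$. Taking its $G_-$-component $\gamma_-$ defines a morphism $\iota:\Lambda_M\to\mathcal Z$.

We show that the coefficients of $E$ are polynomial functions of $\gamma_-$. The coefficient $E_a$ has poles only at points $x\in\Sigma$, and $\bar E_a$ has poles only where $p^{a-1}x\in\Sigma$. Suppose that $E_1,\dots,E_{a-1}$ are known, and let $x\in\Sigma$.

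* If $p^{a-1}x\notin\Sigma$, then (7) determines the polar part of $E_a$ at $x$.
* If $p^{a-1}x\in\Sigma$, then $E_a((1+t)x)$ is an entry of $\gamma_E$. Regularity of the corresponding entry of $\gamma_-^{-1}\gamma_E$ determines its polar part.

Since $E_a(\infty)=0$, these polar parts determine $E_a$.

By Lemma 4 and (6), the coefficients of $E$ and $(\det Y)^{-1}$ generate $\mathcal O(\Lambda_M)$. So $\iota$ is injective on points and on tangent vectors. As $\Lambda_M$ has pure dimension $L$, Step 3 shows that it is smooth.

Every component of $\Lambda_M$ dominates the irreducible scheme $\mathcal Z$. By injectivity there is only one component. A Cohen–Macaulay sheaf with full support on a smooth variety is locally free. So $\mathcal M$ is a vector bundle on $\Lambda_M$, of some rank $\rho$.

### Step 5. The rank is one

Every simple module has a generalized weight space that is cyclic over $\mathbb C[X_1,\dots,X_L]$. Indeed, repeatedly remove the longest possible run of equal last letters. By [GV], the resulting weight space is an outer product of Kato modules $[\xi]\circ\dots\circ[\xi]$. Each Kato module is the quotient of a polynomial ring by a maximal ideal of its symmetric polynomials, so it is cyclic.

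Regard $M$ as a left $H^Y$-module $N'$ through $*$. Take generic $\mathbf x\in(\mathbb C^*)^L$, and consider
$$N'=\mathbb C_{\mathbf x}\otimes_{\mathbb C[X^{\pm1}]}\mathbb H\otimes_{H^Y}N'=(\mathbb C_{\mathbf x}\otimes_{\mathbb C[X^{\pm1}]}\mathbb He)\otimes_Z\mathcal N'.$$
Every fibre of this $Z$-module has dimension divisible by $\rho$.

By (8), the image of $Z$ contains the commuting operators $h_j(\mathbf x)$. As all $\mathbf x_{i+1}/\mathbf x_i\to0$, the factors of $h_j$ to the left of $\pi$ tend to $T_i$, and those to its right tend to $T_i^{-1}$. So $h_j(\mathbf x)\to Y_j$.

Cyclicity is an open condition. Near the limit, the sum of generalized eigenspaces of the $h_j(\mathbf x)$ that converges to the weight space above is therefore a nonzero cyclic $Z$-summand. Its nonzero fibres have dimension one, so $\rho=1$. This proves (a).

### Step 6. Proof of (b)

By (P) and Lemma 1, the series $E'$ has the pole locations used in Step 4. So it is recovered from its point of $\mathcal Z$ by the same polynomial recursion.

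Since $\iota$ is dominant, $E'$ is a coefficientwise limit of series $E_{\zeta_j}$ with $\zeta_j\in\Lambda_M$. By (6), the spectra of $Y$ at $\zeta_j$ converge to $\{\eta_i\}\subset\mathbb C^*$. The variety $\Lambda_M$ is finite over the space of spectra. So a subsequence converges to some $\zeta\in\Lambda_M$, and $E_\zeta=E'$. ∎

### Proof of Theorem A

Apply Theorem 8 to $M$ and, by Lemma 5, to $N^*$. By (3), $W_\lambda$ is a line bundle on the finite scheme $\Lambda_M\cap\Lambda_N$, hence is free of rank one. This scheme is the intersection of two smooth $L$-dimensional subvarieties of a smooth $2L$-dimensional variety. So it is a local complete intersection.

Symmetric functions of the $X_i$ and of the $Y_i$ act on $W_\lambda$ by scalars. By Lemma 4 and Proposition 6, the Bethe algebra is therefore the whole ring $\mathcal O(\Lambda_M\cap\Lambda_N)$. Artinian complete intersections are Frobenius, and each local factor has a one-dimensional socle. ∎

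## 5. Baxter polynomials

We now identify $\Lambda_N$ with the locus of dressed vacuum forms.

### 5.1. One nesting step

Let $\zeta=(X,Y,v,w)\in\mathcal C_L$, $y\in\mathbb C^*$ and $\epsilon=\pm1$. Define $(\tilde X,Y,\tilde v,\tilde w)$ as follows.

* If $\epsilon=-1$, assume $y\notin\operatorname{spec}Y$. Put $f=(y/p-Y)(y-Y)^{-1}$ and $(\tilde X,\tilde v,\tilde w)=(Xf,v,wf)$.
* If $\epsilon=1$, assume $y/p\notin\operatorname{spec}Y$. Put $f=(y-Y)(y/p-Y)^{-1}$ and $(\tilde X,\tilde v,\tilde w)=(fX,fv,w)$.

The new quadruple satisfies (1), but $\tilde X$ may be singular. Write $P=\det(x-X)$ and $\det(x-\tilde X)=x^\ell P'(x)$, with $P'(0)\ne0$.

**Lemma 9.** *There is a point $\zeta'\in\mathcal C_{L-\ell}$ with $\det(x-X')=P'$ and*
$$E_\zeta(1-y\tau)^\epsilon=(1-z\tau)^\epsilon E_{\zeta'},\qquad z=yp^{\epsilon\ell}\,\frac{P(p^{-\epsilon}x)P'(p^\epsilon x)}{P(x)P'(x)}. \tag{11}$$
*The spectrum of $Y'$ is that of $Y$ with one string removed. The string is $y/p,\dots,y/p^\ell$ if $\epsilon=-1$, and $y,\dots,p^{\ell-1}y$ if $\epsilon=1$. While $\ell$ is constant, $\zeta'$ depends holomorphically on $(\zeta,y)$.*

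*Proof.* We first prove (11) with $E_{\zeta'}$ replaced by the series $\tilde E$ of the new quadruple.

Let $\epsilon=-1$. Put $\psi(x)=w(x-X)^{-1}$ and $\tilde\psi(x)=\tilde w(x-\tilde X)^{-1}$. Define $z=y+\psi(x)v-\tilde\psi(x)v$. Relation (1) gives
$$Y(px-X)=p(x-X)Y+vw,\qquad (Y-y)(px-X)=p(x-\tilde X)(Y-y)+vw.$$
These identities imply
$$\psi(x)Y-z\psi(px)=\tilde\psi(x)(Y-y),$$
as one checks by multiplying on the right by $px-X$. Together with the definition of $z$, this gives
$$sE(x,s)-zE(px,s)=\tilde E(x,s)(s-y),$$
that is, $(1-z\tau)E=\tilde E(1-y\tau)$. Setting $s=y$ and using (6) gives the stated formula for $z$.

For general $y$, the transformation with $\epsilon=1$ is inverse to this one, up to change of basis. So the identity holds for $\epsilon=1$, and it extends by continuity to all allowed $y$.

Next we remove the nilpotent part of $\tilde X$. Let $\epsilon=-1$ and $\ell>0$. If a nonzero row $\eta$ satisfies $\eta\tilde X=0$, then (1) gives
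$$(\eta v)w=\eta(y-Y)X\neq0.$$
So $\tilde X$ has corank one and $v\notin\operatorname{im}\tilde X$. The generalized kernel $J$ of $\tilde X$ therefore has a basis with $\tilde Xb_j=b_{j-1}$, where $b_0=0$. We have
$$p\tilde XYb_j-Yb_{j-1}=v\,(\tilde wb_j).$$
By induction on $j$, the left side lies in $\operatorname{im}\tilde X$. It follows that $\tilde wb_j=0$ and $Yb_j\in\langle b_1,\dots,b_j\rangle$. Since $fb_1=0$, the diagonal entries of $Y$ on $J$ are $y/p^j$.

Let $\zeta'$ be the induced quadruple on $\mathbb C^L/J$. Because $J$ is invariant and $\tilde wJ=0$, we have $E_{\zeta'}=\tilde E$.

For $\epsilon=1$, a nonzero $b\in\ker\tilde X$ satisfies $v(wb)=X(pY-y)b\ne0$. The transposed argument shows that the generalized left kernel of $\tilde X$ is $Y$-stable, annihilates $\tilde v$, and has $Y$-eigenvalues $y,\dots,p^{\ell-1}y$. Let $\zeta'$ be the restriction to its annihilator.

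Holomorphic dependence follows from that of the spectral projector of $\tilde X$ at $0$. ∎

Call $\zeta$ a **Bethe point** for $(g,\lambda)$ if the steps with parameters $(y_a,\epsilon_a)$, for $a=1,\dots,k$, are successively defined and have $\ell=\lambda_a$. At such a point,
$$\operatorname{spec}Y=\bigsqcup_a q^{-1}\Delta_a. \tag{12}$$
Moreover, (11) gives $E_\zeta\prod_a(1-y_a\tau)^{\epsilon_a}=D_Q$, where $Q_a$ is the characteristic polynomial of $X$ after $a$ steps.

### 5.2. The support of the twist module

Fix $\lambda$, and consider the open condition on $g$
$$g_aq^{\pm(\lambda_a+1)}\notin\Delta_b\qquad(a<b). \tag{13}$$
It holds under the hypotheses of Theorem B. If (12) and (13) hold, then the first step is defined. It has $\ell\le\lambda_1$, because the string removed in Lemma 9 must lie in $\operatorname{spec}Y$.

**Proposition 10.** *Under* (13), *the points of $\Lambda_N$ are exactly the Bethe points.*

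*Proof.* **Generic twist.** Suppose first that the strings $\Delta_a$, enlarged by their outer neighbours, are pairwise disjoint. Under (12), $Y$ then has distinct eigenvalues $\eta_i$. In its eigenbasis, (1) reads
$$(p\eta_j-\eta_i)X_{ij}=v_iw_j.$$
Let $\Lambda'$ be the locus where (12) holds and:

* $v_i=0$ on each string with $\epsilon_a=1$, except possibly at its lowest element;
* $w_i=0$ on each string with $\epsilon_a=-1$, except possibly at its highest element.

On $\Lambda'$, the equations with $\eta_i=p\eta_j$ hold automatically and leave $X_{ij}$ free. The other equations determine the remaining entries of $X$. So $\Lambda'$ is the image of an open subset of a vector space, and is irreducible. Its dimension is at most $L$, because the spectrum of $Y$ is fixed.

The proof of Lemma 9 shows that Bethe points lie in $\Lambda'$. Here we use that each step multiplies the coordinates of $v,w$ on the other strings by nonzero numbers.

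Conversely, take a point of $\Lambda'$. If $\epsilon_1=-1$, then $\tilde w$ vanishes on the span of the first string. By (1), $\tilde X$ raises $Y$-eigenvalues by $p$ on this span. So the span is invariant, $\tilde X$ is nilpotent on it, and $\ell=\lambda_1$. The case $\epsilon_1=1$ is the transpose. By induction, $\Lambda'$ is the set of Bethe points.

Since $\Lambda_N$ is closed of dimension $L$, it remains to show $\Lambda_N\subset\Lambda'$. Let $\zeta\in\Lambda_N$. Its image $\zeta^*$ under (2) lies in $\Lambda_{N^*}$. Apply Lemma 7 and both parts of Lemma 1 to the factors of $N^*$.

* On the string of a row, $E_{\zeta^*}$ can have a pole only at the lowest letter. Indeed, a pole at $x$ requires the lowest letter to be among $x,px,p^2x,\dots$.
* On the string of a column, the same reasoning shows that $\bar E_a$ can have a pole only when $p^{a-1}x$ is the highest letter.

In (4), the residue at the $i$-th eigenvalue of $X$ is $w_i\,((s-Y)^{-1}v)_i$. Its second factor is nonzero by Lemma 4. So the absence of that pole forces $w_i=0$. Likewise, the absence of a pole in (5) forces $v_i=0$. Since (2) exchanges $v$ and $w$, we conclude that $\zeta\in\Lambda'$.

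**General twist.** Let $g$ vary. The sheaves $\mathcal N$ form a finite projective module over $\mathbb C[X^{\pm1}]^{S_L}[g_1^{\pm1},\dots,g_k^{\pm1}]$. Its support $\mathbf\Lambda\subset\mathcal C_L\times(\mathbb C^*)^k$ is closed and has fibres $\Lambda_N$. Each component of $\mathbf\Lambda$ dominates $(\mathbb C^*)^k$.

So a point $(\zeta,g)\in\mathbf\Lambda$ satisfying (13) is a limit of Bethe points with generic twist. By continuity, its first step has $\ell\ge\lambda_1$, hence $\ell=\lambda_1$. The points $\zeta'$ then converge as well. By induction, $\zeta$ is a Bethe point.

Conversely, near any Bethe pair $(\zeta,g)$, the set of Bethe pairs is cut out successively by $\lambda_1+\dots+\lambda_k=L$ holomorphic equations. At step $a$, these say that the $\lambda_a$ lowest coefficients of $\det(x-\tilde X)$ vanish. So every local component has dimension at least $L+k$. By (12), the fibres over $g$ have dimension at most $L$. Pairs with generic twist are therefore dense in every component, and $(\zeta,g)\in\mathbf\Lambda$. ∎

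**Lemma 11.** *Assume the hypotheses of Theorem B on $(g,\lambda)$. Suppose that $\det(x-X)=Q_0$ at $\zeta$ and $E_\zeta\prod_a(1-y_a\tau)^{\epsilon_a}=D_Q$. Then $\zeta$ is a Bethe point, and $Q$ is the tuple produced by its nesting steps.*

*Proof.* The case $L=0$ is trivial, so let $L>0$. Evaluating at $x=0$ and using (6) gives (12). So the first step is defined; let it produce $z$ and $\zeta'$. Put $\epsilon=\epsilon_1$ and
$$E'=\prod_{a\ge2}(1-z_a\tau)^{\epsilon_a}\prod_{a\ge2}(1-y_a\tau)^{-\epsilon_a}.$$
Then
$$(1-z\tau)^\epsilon E_{\zeta'}=E_\zeta(1-y_1\tau)^\epsilon=(1-z_1\tau)^\epsilon E'. \tag{14}$$

Expand $E'=1+\sum_{j\ge1}x^{-j}E'_{(j)}(s)$. The $E'_{(j)}$ are rational, and their poles in $\mathbb C^*$ lie in
$$\{y_a:\ a\ge2,\ \epsilon_a=1\}\ \cup\ \{p^{-i}y_a:\ a\ge2,\ \epsilon_a=-1,\ 1\le i\le j\}. \tag{15}$$
To see this, build $E'$ from the inside out, using $\tau x^{-i}=p^{-i}x^{-i}\tau$. For a factor with $\epsilon_a=-1$ and a series $I=1+O(x^{-1})$, use
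$$(1-z_a\tau)^{-1}I(1-y_a\tau)-1=(1-z_a\tau)^{-1}\big[(I-1)(1-y_a\tau)+(z_a-y_a)\tau\big],$$
where the bracket is $O(x^{-1})$.

Suppose that $z\ne z_1$. Both tend to $y_1$ at $\infty$, so they first differ at some order $x^{-j}$ with $j\geq1$. By (14), the $x^{-j}$-coefficient of $E'-E_{\zeta'}$ then has a pole at
$$s=g_1q^{\lambda_1}\quad(\epsilon=-1),\qquad s=g_1q^{-\lambda_1-2j}\quad(\epsilon=1).$$

The coefficients of $E_{\zeta'}$ have poles only in (12). By (T), only indices with $g_a=g_1$ can contribute the point just found to (12) or (15). If such an index $a\ge2$ exists, then $\lambda_a\le\lambda_1$ and $\lambda_1>0$. Comparing exponents of $q$ shows that the point lies in neither set, a contradiction.

So $z=z_1$. The ratio $x^\ell P'/(x^{\lambda_1}Q_1)$ is then invariant under $x\mapsto px$, hence equals $1$. Thus $\ell=\lambda_1$, $P'=Q_1$ and $E_{\zeta'}=E'$. Induction on $k$ completes the proof. ∎

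### 5.3. Proof of Theorem B

By §4, the joint eigenvalues on $W_\lambda$ are the series $E_\zeta\prod_a(1-y_a\tau)^{\epsilon_a}$ with $\zeta\in\Lambda_M\cap\Lambda_N$. They are pole-free by Lemma 7 and Step 1. They have the form $D_Q$ by Proposition 10, and $Q$ is unique by Lemma 11.

Conversely, let $D_Q$ be pole-free. Then $E'=D_Q\prod_a(1-y_a\tau)^{-\epsilon_a}$ is pole-free and equals $1$ at $\infty$. Also,
$$E'(0,s)=\prod_a\frac{s-g_aq^{\lambda_a}}{s-g_aq^{-\lambda_a}}=\prod_a\prod_{\eta\in q^{-1}\Delta_a}\frac{s-p\eta}{s-\eta}.$$
Theorem 8(b) gives $E'=E_\zeta$ with $\zeta\in\Lambda_M$. Lemma 11 and Proposition 10 give $\zeta\in\Lambda_N$. ∎

### 5.4. Proof of Corollary C

The module $M$ is real by §2. The polynomiality conditions are necessary by Lemma 1.

Suppose they hold, and let $E'$ be as in §5.3. The assumption on the $w_i$ makes the two sets of poles in (7) disjoint for $a\ge2$. So $E'$ is a polynomial function of its first coefficient, which ranges over an $L$-dimensional vector space. The same recursion applies on $\Lambda_M$. Hence $\Lambda_M$ maps injectively, and so dominantly, to that vector space. The limit argument of Step 6 gives $E'=E_\zeta$ with $\zeta\in\Lambda_M$. So $D_Q$ is pole-free.

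Now let $q>0$ and $|w_i|=|g_a|=1$, and suppose first that the $w_i$ are distinct. On $V^{\otimes L}$, the $T_i$ are real symmetric and $\pi$ is unitary. The adjoint of $T_i+\delta w_j/(w_l-w_j)$ is $T_i+\delta w_l/(w_j-w_l)$, which is a scalar multiple of its inverse. So each $h_j$ is a multiple of a unitary operator.

By (7) and (8), the commuting normal operators $h_j$ generate the Bethe algebra. So all transfer matrices are normal. By continuity they remain normal when the $w_i$ collide. They are therefore simultaneously diagonalizable, and Theorems A and B give the count. ∎

## 6. The rational case

We prove Theorem D by listing every input to §§2–4 that changes.

**Hecke algebra.** Replace $T_i$ by the transposition $s_i$, and put
$$X_{i+1}=s_iX_is_i+s_i,\qquad \varphi_i=s_i+(X_i-X_{i+1})^{-1}.$$
Let $s_i$ act on $V^{\otimes L}$ by $\mathsf P$. Replace $x\mapsto px$ by $x\mapsto x+1$, and rescaling by $1+t$ by translation by $t$. Section 2 is unchanged, with the Yangian in place of the quantum affine algebra.

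**The centre.** Now $\mathbb H$ is the trigonometric Cherednik algebra at critical level, and $H^Y=\mathbb C[Y^{\pm1}]\rtimes S_L$. It is the localization at $\prod_iY_i$ of the rational Cherednik algebra. The Azumaya property and the description of the centre hold by [EG, O], with $X=X_1$, $Y=Y_1$, and (1) replaced by
$$XY-YX+Y=vw.$$
Lemma 4 holds by the same reordering. For $b>0$, the identity $\operatorname{tr}(X^a[X,Y^b])=0$ expresses $b\operatorname{tr}X^aY^b$ through the functions $w(\text{word})v$.

**Transfer matrices.** Define $E$ by (4). We have
$$(s-Y)(x-X)+vw=(x-1-X)(s-Y),$$
so $\bar E_a=-wY^{a-1}(x+a-1-X)^{-1}v$. The argument of Proposition 6 now gives
$$E_1=\operatorname{tr}Y(x-X)^{-1}=\sum_j\frac{h_j}{x-X_j}=\mathsf T_{[\infty]}-\mathsf T_{[x]}.$$
So Proposition 6 holds with $y_a=g_a$, and Lemma 7 follows. The spectrum of $Y$ is read from the $x^{-1}$-term of $E$ at infinity, through $\operatorname{tr}Y^b=wY^{b-1}v$. This replaces (6), and $x=0$ is no longer a special point.

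**Theorem 8.** Steps 1–4 and 6 are unchanged. In Step 5, use the space $M=M\otimes_{H_L}\mathbb H\otimes_{\mathbb C[Y^{\pm1}]}\mathbb C_{\mathbf y}$, where $\mathbf y$ has distinct coordinates. Its fibres over $Z$ have dimensions divisible by $\rho$.

After inverting the $Y_j-Y_l$, the Dunkl embedding identifies $\mathbb H$ with the crossed product of $S_L$ and a commutative ring. That ring is generated by the localized functions of the $Y_j$ and by the momenta
$$P_j=X_j+\sum_{l\ne j}s_{jl}\,\frac{Y_{\max(j,l)}}{Y_l-Y_j}.$$
The elements $\sum_jY_j^bP_j$ are central in this localization. So each $P_j$ acts on $M$ through $Z$. As all $\mathbf y_{i+1}/\mathbf y_i\to0$, we have $P_j\to X_j$. The cyclic weight space again gives $\rho=1$.

**Proof of part 1.** By Schur–Weyl duality for the centralizer of $g$, each multiplicity space of $F(M)$ is $M\otimes_{S_L}N$, with $N$ a simple $H^Y$-module. The module $\mathbb H\otimes_{H^Y}N$ is a Verma module for the rational Cherednik algebra of $S_L$.

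Bellamy [B, Theorem 1.2 and the paragraph after it] proves that the centre surjects onto the endomorphism ring of such a module. He also proves that this ring is polynomial in $L$ variables and that the Verma module is free of rank $L!$ over it. So $\mathcal N$ is a line bundle on a smooth $L$-dimensional subvariety, and the proof of Theorem A applies.

**Proof of part 2.** An eigenvalue of the vector chain comes from a point $\zeta\in\Lambda_N$ with $\det(x-X)=Q_0$. If it is pole-free, Step 6 gives $\zeta'\in\Lambda_M$ with $E_{\zeta'}=E_\zeta$. Lemma 4 then gives $\zeta'=\zeta$. The converse is Lemma 7.

**Proof of part 3.** Tensoring with one-dimensional Yangian modules does not change the Bethe algebra. So we may assume that all highest weights are partitions, and that any two evaluation points are either equal or differ by a non-integer. In the second case, the two factors have an irreducible tensor product in every rank.

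For equal points, Molev [Mo] proves that $L(\alpha)\otimes L(\beta)$ is irreducible exactly when $I_\alpha\setminus I_\beta$ and $I_\beta\setminus I_\alpha$ are non-crossing, where $I_\alpha=\{\alpha_i-i+1: 1\le i\le N\}$. These two differences do not change when we increase $N$ and append zeros. So pairwise irreducibility persists in every larger rank.

The corresponding real Hecke modules therefore have simple pairwise products. By §2 their product is real, and part 1 applies. ∎
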